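# The acyclic edge colouring conjecture holds asymptotically, also for lists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree $\Delta$ has an acyclic edge colouring from any lists of size $\Delta+O(\Delta/\log\Delta)$. The best previously established bound, even without lists, was about $3.142\Delta$. If a fixed bipartite subgraph is excluded, the error term improves to $O(\Delta^{1-c})$. The proof uses entropy compression on two-coloured cycles, started from a semi-random partial colouring that makes these cycles cheap to record.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. An edge colouring is *acyclic* if it is proper and no cycle has only two colours. Let $a'(G)$ be the least number of colours in such a colouring. Let $a'_\ell(G)$ be the least $q$ such that one can be chosen from any lists of $q$ colours on the edges. If $G$ has maximum degree $\Delta$, then $\Delta\le a'(G)\le a'_\ell(G)$.

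Fiamčík [9] and Alon, Sudakov and Zaks [2] conjectured that $a'(G)\le\Delta+2$.

**Previous results.** Alon, McDiarmid and Reed [1] proved $a'(G)\le64\Delta$. The coefficient was lowered to $16$ by Molloy and Reed, to $9.62$ by Ndreca, Procacci and Scoppola, to $4$ by Esperet and Parreau [8], to $3.74$ by Giotis, Kirousis, Psaromiligkos and Thilikos, and to $3.569$ by Fialho, de Lima and Procacci. The current record, $\lceil3.142(\Delta-1)\rceil+1$, is due to Kirousis, Livieratos and Singh [13], who give references for this history.

Cai, Perarnau, Reed and Watts [4] obtained $(1+\varepsilon)\Delta$ when $\Delta$ and the girth are large in terms of $\varepsilon$, and noted that their proof adapts to lists. Without acyclicity, lists of size $(1+o(1))\Delta$ suffice by Kahn's theorem [12].

The preprint arXiv:0803.1455 claims a bound implying $a'(G)\le(1+o(1))\Delta$, but the later literature [4, 13] does not list it among the known results. I also recall that Delcourt, Lang and Postle announced $a'(G)\le(1+o(1))\Delta$ in talks. I know of no written proof of that announcement, nor of a quantitative or list version.

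**New results.**

**Theorem 1.** *Every graph $G$ of maximum degree $\Delta\ge2$ satisfies*
$$a'(G)\le a'_\ell(G)\le\Delta+O(\Delta/\log\Delta).$$

This settles the asymptotic form of the conjecture, and of its list version, for all graphs. The exact bound $\Delta+2$ remains open. Theorem 1 follows from the case $\tau=1$ of the next statement.

**Theorem 2.** *There is an absolute constant $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$ and $0<\tau\le1$. If $G$ has maximum degree at most $\Delta$, and any two vertices are joined by at most $\tau\Delta^2$ paths of length three, then*
$$a'_\ell(G)\le\Big\lceil\Delta+\max\Big\{\Delta^{0.9999},\ \frac{320000\,\tau\Delta}{\log\Delta}\Big\}\Big\rceil .$$

The constants are not optimised.

**Corollary 3.** *For every bipartite graph $F$ there is $c>0$ such that all graphs with no subgraph isomorphic to $F$ satisfy $a'_\ell(G)\le\Delta+O_F(\Delta^{1-c})$.*

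*Proof.* Let $F\subseteq K_{s,s}$. By the Kővári–Sós–Turán theorem, $N(u)\cup N(w)$ spans $O_s(\Delta^{2-1/s})$ edges. Each is the middle edge of at most two $u$–$w$ paths of length three. Apply Theorem 2 with $\tau=O_s(\Delta^{-1/s})$. ∎

**Method.** The starting point is the argument of Sereni and Volec [16] for acyclic vertex colouring, which builds on [1, 8, 15]. One first rules out the dangerous configurations that create too many potential two-coloured cycles. One then colours at random, erasing and recording each two-coloured cycle that appears. The record is shorter than the random input, so the procedure can succeed.

For edge colouring, this procedure alone stalls at about $2\Delta$ colours, because it has no control over the colours next to an edge (see [4]). We therefore start it from a partial colouring in which almost all edges are coloured. Cycles with at least three uncoloured edges are then automatically cheap, as observed in [4]. The dangerous configurations are cycles with at most two uncoloured edges, and most of the paper is spent controlling them.

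For this we use a nibble with equalising coins [12, 14]. The need to control common threats is familiar from conflict-free hypergraph matchings [5, 11]. Those theorems concern conflicts of bounded size, whereas our process handles cycles of length up to a power of $\Delta$. It does so by an encoding argument (Lemma 8) based on the coincidence counting of Broder and Shamir [3].

## 2. Tools

**Local Lemma** [6]. If each of finitely many events has probability at most $P$ and is mutually independent of all but at most $d$ others, and $\mathrm eP(d+1)\le1$, then with positive probability none occurs.

**Read-$k$ inequality** [10]. Let $Y$ be a sum of at most $N$ indicator variables. Suppose each is a function of some members of a family of independent random variables, and each member is used by at most $k$ indicators. Then
$$\Pr(|Y-\mathbb EY|\ge s)\le2\exp\big(-2s^2/(kN)\big).$$

We use entropy compression in the following form.

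**Lemma 4.** *Let $(X_e)_{e\in H}$ be finitely many disjoint sets of size $M\ge2$. Some subsets of their union are forbidden. Each forbidden set has at least two elements and meets each $X_e$ at most once. Suppose that, for all $j\ge2$, each element lies in at most $(M/8)^{j-1}$ forbidden sets of size $j$. Then one can choose an element of each $X_e$ so that the chosen elements contain no forbidden set.*

*Proof.* Suppose not, and fix orderings of all the objects involved. Given a word in $[M]^N$, start with nothing chosen and perform $N$ steps as follows. Take the first $e$ with no chosen element, and choose the element of $X_e$ named by the next letter. If no forbidden set appears, record $0$. Otherwise erase all elements of the first forbidden set that appears; it contains the new element. Record its size $j$ and its index among the at most $M(M/8)^{j-1}$ forbidden $j$-sets meeting $X_e$.

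Read forwards, the record determines the index $e$ and the erased set at every step. Given also the final choices, we can undo the steps and recover the word.

At most $N$ elements are erased in total. So, with $z=2/M\le1$, the number of records is at most
$$z^{-N}\Big(1+\sum_{j\ge2}M(M/8)^{j-1}z^j\Big)^N=(5M/6)^N .$$
Hence $M^N\le(M+1)^{|H|}(5M/6)^N$, which fails for large $N$. ∎

## 3. The random process

From now on $G$ is as in Theorem 2 and $\Delta$ is sufficiently large.

### Parameters

Put
$$\omega=\Delta^{1/10000},\quad \varepsilon=\max\Big\{\frac1\omega,\frac{32\tau}{\log\omega}\Big\},\quad q=\lceil(1+\varepsilon)\Delta\rceil,\quad p=\frac{1-\varepsilon/2}{\Delta},$$
$$L=\lceil\omega^{14}\rceil,\quad \theta=\omega^{-60},\quad T=\lceil14\theta^{-1}\log\omega\rceil,\quad r=\lceil\omega^{80}\rceil,\quad m=\omega^{100},\quad B=m^{40}=\Delta^{0.4}.$$
Then $\varepsilon=o(1)$ and $q\le2\Delta$. Fix lists of size $q$ on the edges. For $0\le t\le T$ define
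$$\rho_t=\mathrm e^{-\theta t},\quad \kappa_t=\frac{\rho_t}{\rho_t+\varepsilon},\quad h_t=\frac{16\tau\rho_t}{(\rho_t+\varepsilon)^2},\quad \lambda_t=2\kappa_t+h_t+\frac1\omega,$$
$$\delta_t=4\theta\big((1+\theta)^t-1\big),\qquad D_0=q,\qquad D_{t+1}=\mathrm e^{-\theta\lambda_t}D_t .$$
Since $\theta\rho_t\le2(\rho_t-\rho_{t+1})$,
$$\theta\sum_{t<T}\lambda_t\le2\int_0^1\Big(\frac2{s+\varepsilon}+\frac{16\tau}{(s+\varepsilon)^2}\Big)ds+1\le4\log\frac2\varepsilon+\frac{32\tau}\varepsilon+1\le6\log\omega .$$
Thus, for $t\le T$,
$$D_t\ge\Delta\omega^{-6},\qquad \tfrac12\omega^{-14}\le\rho_T\le\omega^{-14},\qquad \delta_t\le\omega^{-45}.\tag{1}$$

### Items and circuits

An *item* is a pair $(uv,c)$, where $c$ is in the list of the edge $uv$. It has three *slots*: the edge $uv$ and the *vertex slots* $(u,c)$ and $(v,c)$. Two distinct slots belong to at most one common item. Distinct items *overlap* if they share a slot. A set of items is *proper* if no two overlap. Proper sets are exactly the proper partial colourings from the lists.

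A *circuit* is a proper set of items that colours a cycle of length at most $L$ with two colours. For $\ell\ge4$, an edge lies in at most $\Delta^{\ell-4}\cdot\tau\Delta^2$ cycles of length $\ell$. Hence
$$\text{each item lies in at most }\tau q\Delta^{\ell-2}\text{ circuits of size }\ell.\tag{2}$$

### The rounds

There are rounds $0,\dots,T-1$, and *time $t$* is the moment after $t$ rounds. At time $t$ we have a set $\varphi_t$ of *accepted* items and a set of *available* items. Initially $\varphi_0=\varnothing$ and all items are available. An edge is *free* if none of its items has yet been activated. An item is *live* if it is available and its edge is free.

Distinct available items $x,y$ *threaten* each other if some circuit $C$ contains both and $C\setminus\{x,y\}\subseteq\varphi_t$. We call $C$ a *threat circuit* of $x$. For available $x$, let $K_t(x)$ be the set of live items that threaten $x$ or share a vertex slot with $x$. This includes $x$ if $x$ is live.

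Round $t$ is as follows, with all random choices independent.

1. *Activate* each live item with probability $1-\exp(-\theta/D_t)$.
2. Accept each activated item that overlaps no other item activated in this round.
3. For each available $x$, toss a coin with success probability $\min\{1,\exp(\theta|K_t(x)|/D_t-\theta\lambda_t)\}$. The item $x$ stays available if and only if its coin succeeds and no item of $K_t(x)$ was activated.

Once an item is activated, it and all items overlapping it cease to be live. So an accepted item overlaps no item activated in any round, and $\varphi_t$ is proper. Also, an available item shares no vertex slot with an accepted item.

The set $\varphi_t$ may contain circuits. We keep track of available items on non-free edges so that these edges can be recoloured later.

The process is *good at time $t$* if the following hold.

* **(G1)** Every edge has between $(1-t\theta^3)D_t$ and $(1+t\theta^3)D_t$ available items.
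* **(G2)** Every vertex slot belongs to at most $(\kappa_t+\delta_t)D_t$ live items.
* **(G3)** Every available item is threatened by at most $(h_t+\frac1{2\omega})D_t$ live items.
* **(G4)** For all vertices $u\ne w$ and every colour $c$, there are at most $B$ colours $d\neq c$ for which $\varphi_t$ contains a $u$–$w$ path of length at most $L$ that uses $d$ and no colour outside $\{c,d\}$.
* **(G5)** Any two distinct live items have at most $2B$ common live threats.

The process is good at time $0$. Let $\mathcal G_t$ be the event that it is good at all times *before* $t$.

Let $C$ be a threat circuit of $x=(uv,c)$, with other available item $y$. Call the colour $d\ne c$ of $C$ its *second colour*. The set $C\setminus\{x,y\}$ forms two disjoint paths, possibly of length zero, from $u$ and $v$ to the ends of $y$. We call them the *arms* of $C$.

**Lemma 5.** *Let $x=(uv,c)$ be available at time $t$.*

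*(a) For each $d$, at most one threat circuit of $x$ has second colour $d$. Moreover, $x$ has at most $2\Delta$ threats.*

*(b) If (G4) holds, every slot not belonging to $x$ is used by at most $2B$ threat circuits of $x$. In particular, every slot belongs to at most $2B$ threats to $x$.*

*Proof.* (a) Starting at $u$ or $v$, follow edges of $\varphi_t$ coloured $d,c,d,\dots$ for as long as possible. This traces an arm. It stops exactly at an end of $y$, because no accepted item has a vertex slot of $y$. So $d$ determines the circuit. At least one arm is nontrivial, so $d$ appears at $u$ or $v$ in $\varphi_t$.

(b) A vertex slot at $u$ or $v$ that does not belong to $x$ determines $d$. Any other slot not belonging to $x$ specifies a vertex $w\notin\{u,v\}$ of the circuit. This vertex lies on an arm, so (G4), applied to $u,w$ and to $v,w$, leaves at most $2B$ values of $d$. ∎

Condition on a history that is good at time $t$. By (G2), (G3) and (1), $|K_t(x)|\le\lambda_tD_t$. So for available $x$,
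$$\Pr(x\text{ stays available})=\mathrm e^{-\theta\lambda_t}.\tag{3}$$
For live $x$, let $\Gamma_t(x)$ be the disjoint union of $K_t(x)$ and the other available items on the edge of $x$. By (G1), there are at least $(1-\theta)D_t$ of the latter. The item $x$ stays live exactly when its coin succeeds and nothing in $\Gamma_t(x)$ is activated. Hence
$$\Pr(x\text{ stays live})\le\exp(-\theta\lambda_t-\theta+\theta^2).\tag{4}$$

## 4. Three counting lemmas

A *pattern at time $t$* is a nonempty set of items, each carrying one of the following statements.

| Statement | Weight |
|---|---|
| $x$ is activated in round $i$ (for a specified $i<t$) | $(\rho_i-\rho_{i+1})p$ |
| $x\in\varphi_t$ | $(1-\rho_t)p$ |
| $x$ is live at time $t$ | $\rho_tD_tp$ |

The *weight* of the pattern is the product of these weights, multiplied by $\omega^{29}$ for each overlapping pair of its items. The pattern is *true* if all its statements hold.

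**Lemma 6.** *For a pattern at time $t$ with at most $m$ items and weight $W$, the probability that it is true and $\mathcal G_t$ holds is at most $2W$.*

*Proof.* An item of $\varphi_t$ was activated in some round $i<t$. Summing over these rounds, we may assume that only the first and third kinds of statement occur.

Condition on a history that is good at time $i<t$. For distinct non-overlapping live items $x,x'$,
$$|\Gamma_i(x)\cap\Gamma_i(x')|\le9+12B+2B\le15B.$$
The three terms count items that share a slot with both, items that share a slot with one and threaten the other (Lemma 5), and common threats (G5). If $x,x'$ overlap, their common slot adds at most $2D_i$ items.

Let $S$ be a set of at most $m$ live items with at most $k$ overlapping pairs. We have
$$\Big|\bigcup_{x\in S}\Gamma_i(x)\Big|\ge\sum_{x\in S}|\Gamma_i(x)|-15m^2B-2kD_i.$$
By (4), all of $S$ stays live with probability at most
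$$\exp\big(|S|(-\theta\lambda_i-\theta+\theta^2)\big)\cdot\exp(15\theta m^2B/D_i+2\theta k).$$
Requiring also that $j$ specified items are activated in this round multiplies the bound by $(\theta/D_i)^j$. Indeed, that requirement is either incompatible with the survival of $S$ or independent of it.

Multiply these bounds over the rounds, taking $S$ to be the items that the pattern requires to survive each round, and $k$ to be the number of overlapping pairs in the pattern. By (1), the second exponential factors contribute at most $2\rho_T^{-2k}\le2\omega^{29k}$. An item activated in round $i$ contributes at most $\theta\rho_i\mathrm e^{T\theta^2}/q$. An item live at time $t$ contributes at most $\rho_tD_t\mathrm e^{T\theta^2}/q$. Finally, $\theta\rho_i\le(1+\theta)(\rho_i-\rho_{i+1})$ and $(1+\theta)\mathrm e^{T\theta^2}/q\le p$. ∎

The *load* of a family of patterns is the largest number of its members that use one slot. Families are indexed and may contain repetitions. The next lemma is a variant of the disjointness argument of Erdős and Tetali [7].

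**Lemma 7.** *Fix a family of patterns at time $t$, each with at most $2L$ items, of total weight at most $\mu$, where $\mu>0$. Outside an event of probability at most $2^{1-r}$, if $\mathcal G_t$ holds then, for every $b$, every subfamily of true patterns with load at most $b$ has at most $2\mu+6Lrb$ members.*

*Proof.* Let $Z$ count ordered $r$-tuples of true members, no two of which share a slot. The union of such a tuple has at most $2Lr\le m$ items, and its weight is the product of the weights. By Lemma 6, $\mathbb E[Z\mathbf 1_{\mathcal G_t}]\le2\mu^r$. So $Z\mathbf 1_{\mathcal G_t}>(2\mu)^r$ has probability at most $2^{1-r}$.

In a subfamily of load at most $b$, each member shares a slot with at most $6Lb$ members. If it has more than $2\mu+6Lrb$ members, all true, then greedy selection gives $Z>(2\mu)^r$. ∎

Now fix a set $R$ of at most four vertices and two colours $c,c'$, possibly equal. A *tour* is a sequence of between $1$ and $4r$ directed paths made of items, such that:

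* each path starts in $R$, has length between $1$ and $L$, and uses at most two colours;
* the union of the paths is proper.

Traverse the paths in order. A vertex is *known* if it is in $R$ or has already been visited. A step is *new* if its edge has not been traversed before. A new step is *fresh* if its colour differs from $c$, $c'$ and all earlier colours. A new step is a *coincidence* if it ends at a known vertex. A step may be both. A tour is *tight* if it has at least as many coincidences as fresh steps.

We will use the following observation.

$(*)$ *If a path of a tour has a new step, and its last vertex is known before the path starts, then the path contains a coincidence.*

Indeed, its last new step ends either at its last vertex or at an end of an edge traversed by an earlier path.

A fresh colour costs a factor of about $\Delta$ to describe, and a coincidence saves nearly that much. This gives the next lemma.

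**Lemma 8.** *For fixed $t,R,c,c'$, the probability that $\mathcal G_t$ holds and $\varphi_t$ contains more than $m^{30r}$ tight tours is at most $2^{-r}$.*

*Proof.* Give each step a *value*. A step that is not new has value $1$. A new step has value $1/\Delta$, multiplied by $1/q$ if it is fresh and by $\Delta/m^2$ if it is a coincidence. The value of a tour is the product of the values of its steps.

Given an initial part of a tour, consider the possible next steps of a prescribed non-fresh colour. If an edge already traversed at the current vertex has that colour, the step is forced by properness. Otherwise the step is new. There are at most $\Delta$ choices, of which at most $4+4rL\le m$ end at a known vertex. In both cases the total value of the choices is at most $1+1/m$. The same bound holds for all fresh steps together, since each edge has $q$ colours.

For each path there are at most $4L$ choices of start and length. For each of its first two steps there are at most $8r+3\le m$ options: a specified non-fresh colour, or "fresh". Later colours are determined by alternation. So the total value of all tours is at most
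$$\sum_{n=1}^{4r}(4Lm^2)^n(1+1/m)^{nL}\le m^{12r}.$$

A tour has at most $8r$ fresh steps, and $q\le2\Delta$. So a tight tour with $a$ distinct items has value at least $\Delta^{-a}(2m^2)^{-8r}$. By Lemma 6, the probability that it lies in $\varphi_t$ and $\mathcal G_t$ holds is at most $2\Delta^{-a}$. The expected number of tight tours in $\varphi_t$, counted on $\mathcal G_t$, is therefore at most $2(2m^2)^{8r}m^{12r}$. Apply Markov's inequality. ∎

## 5. The process stays good

Until the last paragraph of Section 6, assume that
$$|V(G)|\le\exp(\omega^{76}).\tag{5}$$
We discard several exceptional events, each of probability at most $2^{1-r}$. Their number is bounded by a fixed polynomial in $|V(G)|$ and $\Delta$. So their union has probability at most $\exp(-\omega^{79})$.

We show that, outside these events, $\mathcal G_t$ implies that the process is good at time $t$. By induction it is then good at all times.

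**(G1) and (G2).** For these two properties we pass from a history good at time $t$ to time $t+1$.

For an edge $e$, sum the indicators that its available items stay available. By (3), the mean lies between $(1-t\theta^3)D_{t+1}$ and $(1+t\theta^3)D_{t+1}$.

For a vertex slot $P$, let $\nu D_t$ be the number of live items containing $P$, so that $\nu\le\kappa_t+\delta_t\le1$. For each such item $x$, let $Y_x$ indicate that its coin succeeds and that no item of $\Gamma_t(x)$ avoiding $P$ is activated. Then $\sum Y_x$ bounds the number of live items containing $P$ at time $t+1$. By (4),
$$\mathbb E\sum Y_x\le \mathrm e^{\theta^2}g(\nu)D_{t+1},\qquad\text{where } g(\nu)=\nu\mathrm e^{\theta(\nu-1)}.$$
On $[0,1]$ we have $g\le1$ and $0\le g'\le1+\theta$. Since $\kappa_{t+1}=\kappa_t/(\kappa_t+(1-\kappa_t)\mathrm e^\theta)$, we also have $g(\kappa_t)\le\kappa_{t+1}+\theta^2$. So the mean is at most
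$$\big(\kappa_{t+1}+(1+\theta)\delta_t+3\theta^2\big)D_{t+1}=(\kappa_{t+1}+\delta_{t+1}-\theta^2)D_{t+1}.$$

Each of the two sums has at most $q$ terms. Each coin affects at most one term. Each activation affects at most $3$ terms through shared slots, and at most $2B$ through threats by Lemma 5(b). By the read-$3B$ inequality, a deviation of $\theta^3D_{t+1}$ has probability at most
$$2\exp\big(-2\theta^6D_{t+1}^2/(3Bq)\big)\le2^{-r}.$$
This gives (G1) and (G2).

**(G4).** Suppose it fails at time $t$ for $u,w,c$. Take $R=\{u,w\}$ and $c'=c$, and fix a path for each offending colour $d$. Any sequence of $r$ distinct such colours gives a tour. Each path has exactly one fresh step and, by $(*)$, a coincidence. This gives at least $(B-r)^r>m^{30r}$ tight tours, which Lemma 8 excludes.

**(G5).** Suppose that distinct live items $x,x'$, of colours $c,c'$, have more than $2B$ common live threats. Let $R$ consist of the ends of their edges. For each common threat $y$, fix threat circuits $C\ni x,y$ and $C'\ni x',y$, with colour sets $\{c,d\}$ and $\{c',d'\}$.

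By Lemma 5(a), each of $d,d'$ determines $y$. The same lemma applied to $y$ shows that $\{c,d\}\ne\{c',d'\}$. Discard the at most two $y$ with $d=c'$ or $d'=c$. For the others, $d,d'\notin\{c,c'\}$.

There are at least $(B-4r)^r>m^{30r}$ sequences $y_1,\dots,y_r$ whose sets $\{d,d'\}$ are pairwise disjoint. For each $y_i$ in turn, list the nontrivial arms of $C$ and then those of $C'$, directed towards $y_i$. This is a tour, and its fresh colours determine the sequence. We show that it is tight, which Lemma 8 excludes. Consider the arms belonging to one $y=y_i$.

*Case $c=c'$.* Then $d\ne d'$ and $y$ has colour $c$. All four arms are nontrivial, and they contain two fresh steps. Each arm of $C'$ starts with a new step of colour $d'$ and ends at a vertex already reached by an arm of $C$. By $(*)$ there are two coincidences.

*Case $c\ne c'$.* Then $y$ has colour $d=d'$, and there is one fresh step. Take a nontrivial arm of $C$, ending at a vertex $a$. Its first step is new. If $a$ was known before this arm, $(*)$ gives a coincidence.

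Otherwise $a\notin R$, and every edge at $a$ traversed before the arms of $C'$ has colour $c$ or $d$. The arm of $C'$ ending at $a$ is then nontrivial. Its last edge has colour $c'$, so its last step is new and is a coincidence.

**(G3).** Fix an item $x$. For each circuit $C\ni x$ and each $y\in C\setminus\{x\}$, take the pattern "$y$ is live at time $t$ and $C\setminus\{x,y\}\subseteq\varphi_t$". By (2), the total weight is at most
$$\tau qp\,\rho_tD_t\sum_{\ell\ge2}(\ell-1)\big((1-\rho_t)(1-\varepsilon/2)\big)^{\ell-2}\le\frac{8\tau\rho_tD_t}{(\rho_t+\varepsilon)^2}=\frac{h_tD_t}2 .$$
We have already established (G4) at time $t$. So if $x$ is available, the true patterns have load at most $2B$, by Lemma 5(b). By Lemma 7 there are at most $h_tD_t+12LrB\le(h_t+\frac1{2\omega})D_t$ of them.

## 6. The end of the process

Write $\varphi=\varphi_T$. The words available, live, free and threat now refer to time $T$.

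A *defect* is either

* a pair of overlapping items activated in the same round, or
* a circuit contained in $\varphi$.

An edge is *defective* if one of its items lies in a defect. Let $H_0$ be the set of edges that are free or defective. Every edge outside $H_0$ is coloured by $\varphi$. An available item $x$ is *safe* if no circuit $C\ni x$ has $C\setminus\{x\}\subseteq\varphi$.

**Proposition 9.** *With positive probability, and without assuming (5), the following hold.*

* **(P1)** *Every edge has at least $D_T/2$ safe items.*
* **(P2)** *Every vertex is incident with at most $\Delta\omega^{-13}$ edges of $H_0$.*
* **(P3)** *Every available item has at most $D_T/\omega$ threats on edges of $H_0$, and at most $2B$ threats on any one edge.*

*Proof.* We first keep assumption (5), so the process is good at all times outside the discarded events.

**Simultaneous activations.** Suppose that $x$ is available at some time $t$, and a circuit $C\ni x$ satisfies $C\setminus\{x\}\subseteq\varphi_t$. Then two items of $C\setminus\{x\}$ were activated in the same round. Otherwise the last of them would have threatened $x$ when it was activated, making $x$ unavailable.

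It follows that every circuit in $\varphi$ has two items activated in the same round. Indeed, if it has a unique last item, apply the previous statement to that item just before its activation.

Specifying a common activation round for two given items, and summing over rounds, contributes weight at most $\sum_i(\rho_i-\rho_{i+1})^2p^2\le\theta p^2$, apart from any overlap factor. So the possible defects with an item on a given edge $f$ are described by a family $\mathcal D_f$ of patterns of total weight at most
$$3q^2\theta p^2\omega^{29}+\sum_{\ell=4}^Lq^2\Delta^{\ell-2}\binom\ell2\theta p^\ell\le12\theta\omega^{29}+2\theta L^3\le\zeta:=\omega^{-17}.\tag{6}$$
In a circuit pattern here, two items have a specified common round and the others are stated to lie in $\varphi$.

**Few defects use one slot.** All activations at a given slot occur in a single round. At a good time $t$, the slot belongs to at most $2D_t$ live items, each activated with probability at most $\theta/D_t$. Discarding an event of probability at most $T(2\theta)^r\le2^{-r}$ for each slot, we may assume that every slot belongs to at most $r$ activated items. A slot is then used by at most $3r^2$ defects of the first kind.

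A slot belongs to at most one accepted item, and by (G4) this item lies in at most $B$ circuits of $\varphi$. Hence:
$$\text{the defects using a given slot together involve at most }2BL\text{ edges.}\tag{7}$$

For loads $b\le5B^2L$, the term $6Lrb$ in Lemma 7 is at most $\Delta^{0.9}$.

**(P1).** Fix an edge $e$. For each item $x$ on $e$ and each circuit $C\ni x$, take the patterns on $C\setminus\{x\}$ in which two items have a specified common round and the others lie in $\varphi$. Their total weight is at most
$$\sum_{\ell=4}^Lq^2\Delta^{\ell-2}\binom\ell2\theta p^{\ell-1}\le2\theta L^3\Delta\le\zeta\Delta.$$
For each available unsafe $x$ on $e$, select one such true pattern with $C\setminus\{x\}\subseteq\varphi$.

A given slot belongs to at most one accepted item, say of colour $c$. If the pattern selected for $x$ contains that item, then either $x$ has colour $c$, or $c$ is the other colour of $C$. In the second case (G4), applied to the ends of $e$, leaves at most $B$ choices for the colour of $x$. So the load is at most $B+1$.

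By Lemma 7, at most $2\zeta\Delta+\Delta^{0.9}=o(D_T)$ available items on $e$ are unsafe. Now (G1) gives (P1).

**(P2).** Fix a vertex $v$. The patterns "$x$ is live", for items $x$ on edges at $v$, have total weight at most $2\rho_T\Delta D_T$. The true ones have load at most $2D_T$. So at most $4\rho_T\Delta D_T+12LrD_T$ of them are true. Each free edge has at least $D_T/2$ live items, so at most $9\Delta\omega^{-14}$ edges at $v$ are free.

For each defective edge $f$ at $v$, select a pattern of $\mathcal D_f$ describing an actual defect. By (7) the load is at most $2BL$. By (6) and Lemma 7, there are at most $2\zeta\Delta+\Delta^{0.9}$ such edges. This proves (P2).

**(P3).** The second assertion is Lemma 5(b). For the first, fix $x$. Threats on free edges are live, so (G3) bounds their number by $(16\omega^{-12}+\frac1{2\omega})D_T$.

To count threats on defective edges, consider all pairs $(C,y)$, where $C\ni x$ is a circuit and $y\in C\setminus\{x\}$. Write $S=C\setminus\{x,y\}$, and let $f$ be the edge of $y$. By (2),
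$$\sum_{(C,y)}p^{|S|}\le q\sum_{\ell\ge2}(\ell-1)(1-\varepsilon/2)^{\ell-2}\le8\Delta\omega^2 .$$
For each pair take the following patterns.

1. "$S\subseteq\varphi$", together with a member of $\mathcal D_f$ that shares no slot with $S$.
2. "$S\cup Q\subseteq\varphi$", where $Q$ is a circuit such that $Q\cap S\neq\varnothing$, the set $S\cup Q$ is proper, and $Q$ gives $f$ a colour not used by $C$.

Patterns of the first type have total weight at most $\zeta p^{|S|}$.

For the second type, there are at most $q$ choices for the colour of $f$ in $Q$. The other colour of $Q$ is one of the two colours of $C$. Traverse $Q$ starting with $f$, in a fixed direction, and choose the position of its last item outside $S$ in at most $L$ ways. This item is not on $f$, since the colour of $f$ occurs at least twice in $Q$. The steps contribute as follows.

* The item on $f$ contributes at most $p$.
* Each intermediate step is either forced by $S$, or has at most $\Delta$ choices of weight at most $p$. It contributes at most $1$.
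* The last item outside $S$ ends at a vertex of $C$, so it contributes at most $Lp$.
* The remaining steps are forced by $S$.

So the second type has total weight at most $2qL^2p^2\cdot p^{|S|}\le\zeta p^{|S|}$. The whole family has weight at most $16\Delta\omega^{-15}$.

Now suppose $x$ is available, and let $y$ be a threat to $x$ on a defective edge $f$. Choose a threat circuit $C\ni x,y$ and a defect $Q$ with an item on $f$. If $Q\cap S=\varnothing$, then $Q$ and $S$ share no slot, because accepted items overlap no activated item. We obtain a true pattern of the first type.

Otherwise $Q$ contains an accepted item, so it is a circuit in $\varphi$. The colour $\varphi(f)$ differs from the colour of $y$, as $y$ is available. It also differs from the other colour of $C$, which appears on an edge of $S$ adjacent to $f$. We obtain a true pattern of the second type.

Select one pattern in this way for each $y$. By Lemma 5(b), a given slot is used by at most $2B$ of the sets $S$. By (7) and Lemma 5(b), it is used by the chosen defects of at most $2BL\cdot2B$ threats $y$. So the load is at most $5B^2L$. By Lemma 7, $x$ has at most $32\Delta\omega^{-15}+\Delta^{0.9}=o(D_T/\omega)$ threats on defective edges. This proves (P3).

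**Removing assumption (5).** We have shown that under (5), properties (P1)–(P3) hold with probability at least $1-\exp(-\omega^{79})$. For general $G$, generate the process from independent uniform variables, two for each item and round. What happens to an item in one round depends only on the history and the variables within distance $L$ of its edge. Let $E_v$ be the event that one of (P1)–(P3) fails at $v$, at an edge incident with $v$, or at an item on such an edge. Then $E_v$ is determined by the variables in the ball of radius $(T+2)L\le\omega^{75}$ about $v$, and is unchanged if the process is run on the subgraph induced by that ball. This subgraph satisfies (5) and the hypotheses of Theorem 2 with the same $\Delta$ and $\tau$. Hence $\Pr(E_v)\le\exp(-\omega^{79})$. Each $E_v$ is mutually independent of all but at most $\exp(\omega^{76})$ of the other events, so the Local Lemma applies. ∎

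## 7. Proof of Theorem 2

Fix an outcome satisfying (P1)–(P3), and put $\gamma=\omega^{-13}$.

### Cutting long paths

As in [2], we break long two-coloured cycles with a sparse random set of edges. Put each edge in $H_1$ independently with probability $\gamma$. We claim that with positive probability:

1. every vertex is incident with at most $2\gamma\Delta$ edges of $H_1$;
2. every available item has at most $3\gamma\Delta$ threats on edges of $H_1$;
3. every two-coloured path of $\varphi$ with $\lfloor L/2\rfloor$ edges meets $H_1$.

Use one bad event for each vertex in 1, for each available item in 2, and for each starting vertex in 3.

The first two kinds have probability at most $2\exp(-\gamma^2\Delta/(2B))$, by the read-$2B$ inequality, Lemma 5(a) and (P3). At most $\Delta^2$ paths as in 3 start at a given vertex, so the third kind has probability at most $\Delta^2\mathrm e^{-\omega/3}$.

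Each event depends on at most $\Delta^3$ edges. Each edge affects at most $2+2\Delta q+4\Delta L\le\Delta^3$ events. The Local Lemma proves the claim.

Let $H=H_0\cup H_1$, and let $\psi$ be the restriction of $\varphi$ to $E(G)\setminus H$. Then $\psi$ colours every edge outside $H$, and $H$ has maximum degree at most $d_0=3\gamma\Delta$.

### Entropy compression

Let $M=\lfloor D_T/2\rfloor\ge\Delta\omega^{-6}/3$. For each $e\in H$, let $X_e$ be a set of $M$ safe items on $e$. Call these items *candidates*. No candidate overlaps an item of $\psi$. Declare the following sets forbidden:

* overlapping pairs of candidates on different edges;
* sets of candidates that, together with some items of $\psi$, form a properly two-coloured cycle.

We check the hypotheses of Lemma 4. By property 3, a two-coloured cycle with at most two candidates has length at most $L$, so it is a circuit.

*Sizes 0 and 1.* There is no circuit in $\psi$, since all defective edges lie in $H$. No circuit consists of one candidate and items of $\psi$, since candidates are safe. So there are no forbidden sets of these sizes.

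*Size 2.* Two candidates completing a circuit threaten each other. By (P3) and property 2, each candidate lies in at most
$$2d_0+D_T/\omega+3\gamma\Delta\le M/8$$
forbidden pairs.

*Size $j\ge3$.* Fix a candidate $(uv,c)$, and trace a cycle containing it and exactly $j-1$ other candidates, starting from $v$ and moving away from $u$. Once both colours are known, the colour of each step is known. If $\psi$ has an edge of that colour at the current vertex, the cycle must follow it, since no candidate overlaps $\psi$. Otherwise the next item is a candidate.

If the first step from $v$ is in $\psi$, it has at most $\Delta$ choices, and the next candidate then has at most $d_0$. If the first step is a candidate, it has at most $d_0q$ choices. So the second colour and the second candidate together have at most $3\Delta d_0$ choices.

Each later candidate except the last has at most $d_0$ choices. The last is determined: one end is found by continuing forwards along $\psi$, and the other by following $\psi$ backwards from $u$. So the number of forbidden $j$-sets containing $(uv,c)$ is at most
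$$3\Delta d_0^{\,j-2}\le(M/8)^{j-1}.$$
The inequality holds because $3\Delta d_0=9\Delta^2\omega^{-13}\le(M/8)^2$ and $d_0\le M/8$.

Lemma 4 now gives one candidate on each edge of $H$, with no forbidden set chosen. Together with $\psi$, these form an acyclic edge colouring of $G$ from the given lists. Since
$$q=\Big\lceil\Delta+\max\Big\{\Delta^{0.9999},\frac{320000\,\tau\Delta}{\log\Delta}\Big\}\Big\rceil,$$
this proves Theorem 2.

Every graph satisfies the path hypothesis with $\tau=1$. This gives Theorem 1 for $\Delta\ge\Delta_0$. Graphs of smaller maximum degree are covered by applying Theorem 2 with $\Delta_0$ and enlarging the implied constant. ∎

## References

1. N. Alon, C. McDiarmid, B. Reed, Acyclic coloring of graphs, *Random Structures Algorithms* 2 (1991), 277–288.
2. N. Alon, B. Sudakov, A. Zaks, Acyclic edge colorings of graphs, *J. Graph Theory* 37 (2001), 157–167.
3. A. Broder, E. Shamir, On the second eigenvalue of random regular graphs, *Proc. FOCS* (1987), 286–294.
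4. X. S. Cai, G. Perarnau, B. Reed, A. B. Watts, Acyclic edge colourings of graphs with large girth, *Random Structures Algorithms* 50 (2017), 511–533.
5. M. Delcourt, L. Postle, Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings, arXiv:2204.08981.
6. P. Erdős, L. Lovász, Problems and results on 3-chromatic hypergraphs and some related questions, in *Infinite and Finite Sets*, North-Holland, 1975, 609–627.
7. P. Erdős, P. Tetali, Representations of integers as the sum of $k$ terms, *Random Structures Algorithms* 1 (1990), 245–261.
8. L. Esperet, A. Parreau, Acyclic edge-coloring using entropy compression, *European J. Combin.* 34 (2013), 1019–1027.
9. J. Fiamčík, The acyclic chromatic class of a graph (in Russian), *Math. Slovaca* 28 (1978), 139–145.
10. D. Gavinsky, S. Lovett, M. Saks, S. Srinivasan, A tail bound for read-$k$ families of functions, *Random Structures Algorithms* 47 (2015), 99–108; arXiv:1205.1478.
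11. S. Glock, F. Joos, J. Kim, M. Kühn, L. Lichev, Conflict-free hypergraph matchings, *J. London Math. Soc.* 109 (2024).
12. J. Kahn, Asymptotically good list-colorings, *J. Combin. Theory Ser. A* 73 (1996), 1–59.
13. L. Kirousis, J. Livieratos, A. Singh, An improvement on the bound for the acyclic chromatic index, arXiv:2602.14859 (2026).
14. M. Molloy, B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.
15. R. A. Moser, A constructive proof of the Lovász local lemma, *Proc. STOC* (2009), 343–350.
16. J.-S. Sereni, J. Volec, A note on acyclic vertex-colorings, arXiv preprint (2013).
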